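\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tH}{\widehat{H}}
\newcommand{\lS}{\operatorname{\underline{Sdim}}}
\newcommand{\uS}{\operatorname{\overline{Sdim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\ddim}{ddim}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
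\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{thmmain}{Theorem~\ref{thm: main}}
\newtheorem*{thmsmall}{Theorem~\ref{thm: small}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[An additive and monotone dimension]{An additive and monotone dimension for smooth proper categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Rouquier dimension and diagonal dimension are monotone under admissible embeddings, but not additive under tensor products. Serre dimensions are additive, but not monotone. In characteristic zero we construct a real-valued dimension of smooth proper dg categories which has both properties and takes the value $\dim X$ on the derived category of a smooth projective variety $X$. It lies between the two Serre dimensions and does not exceed the diagonal dimension. It is less than one exactly for the categories of Rouquier dimension zero, that is, for ADE quivers.
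\end{abstract}

\maketitle

\section{Introduction}

Semiorthogonal components of derived categories of varieties are commonly regarded as noncommutative varieties, and one would like to know what their dimension is. The answer should give $\dim X$ for $\Db(X)$, should not grow when we pass to a component, and should add up in products. Orlov's conjecture \cite{orlov} asserts that Rouquier dimension \cite{rouquier} meets the first requirement. Elagin and Lunts \cite{EL} proposed the other two as tests for any notion of dimension. Each candidate they examined fails one of the tests, and they asked whether Serre dimension can be modified so as to become monotone.

\begin{problem}[cf.~\cite{EL}]
  Find a dimension of smooth proper dg categories which extends the dimension of varieties and is both monotone and additive.
\end{problem}

The available invariants behave as follows (see \cite{EL}):
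\begin{itemize}
\item Rouquier dimension $\rdim$ is monotone and not additive. The equality $\rdim \Db(X) = \dim X$ has been established, among other cases, for curves \cite{orlov}, some blow-ups of projective spaces \cite{pirozhkov}, toric varieties \cite{FH, HHL} and rational surfaces \cite{KhP};
\item diagonal dimension $\ddim$ \cite{BF} is monotone and not additive;
\item the lower and upper Serre dimensions $\lS$ and $\uS$ are additive and correct on varieties, but not monotone. They differ from each other already for residual categories of Fano complete intersections \cite{KP}.
\end{itemize}

We solve the problem over an algebraically closed field of characteristic zero.

\begin{thmmain}
  There is a function $\delta$ from nonzero smooth proper dg categories to $[0, \infty)$ such that
  \begin{enumerate}
  \item $\delta(\Db(X)) = \dim X$ for every smooth projective variety $X$;
  \item $\delta(\mA) \leq \delta(\T)$ if $\mA$ is an admissible subcategory, or more generally a retract, of $\T$;
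  \item $\delta(\T \otimes \T') = \delta(\T) + \delta(\T')$;
  \item $\lS \T \leq \delta(\T) \leq \min(\uS \T, \ddim \T)$.
  \end{enumerate}
\end{thmmain}

Pirozhkov's argument in \cite{pirozhkov} works because Rouquier dimension does not distinguish an ADE quiver from a point. The function $\delta$ does distinguish them. For instance, the $D_4$ blocks of \cite{pirozhkov} have dimension $2/3$. Moreover, nothing else lies below dimension one.

\begin{thmsmall}
  We have $\delta(\T) < 1$ if and only if $\rdim \T = 0$. In this case $\T$ is a finite product of derived categories of ADE quivers, and $\delta(\T) = 1 - 2/h$, where $h$ is the largest of their Coxeter numbers. In particular $\delta(\T) = 0$ only for finite products of copies of $\Perf k$.
\end{thmsmall}

Together these results obstruct embeddings. For example, a tensor product of $r$ categories of positive Rouquier dimension, such as phantoms, is never a component of a variety of dimension less than $r$ (Corollary~\ref{cor: products}). They also give the inequalities $\uS \geq 0$ and $\lS \leq \ddim$, which contain statements conjectured in \cite{EL}, and they extend to fractional Calabi--Yau components the bound that Kuznetsov \cite{kuznetsov} proved for Calabi--Yau ones (Corollary~\ref{cor: serre}). Dimensions of (fractional) Calabi--Yau categories are also studied in the recent preprint \cite{CY}, and we make no claim of priority in that special case.

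Here is how $\delta$ is built. Write $\T = \Perf A$, so that the Serre functor is given by the dual bimodule $A^*$. A suitable functional $m \in A^*$ represents the fundamental class of $\T$ in $\HH_0(A, A^*)$; for a variety this is the generator of the top cohomology of $\omega_X$. Choose a model of $A$ over a number ring. For a prime $p$ the element $m^{\otimes p}$ is a $C_p$-invariant Hochschild cycle with coefficients in the $p$-th power of the Serre functor. We count how many times it can be divided by the generator of $H^2(C_p, \Z)$, and $\delta$ is the limit of that number divided by $p/2$. Divisibility can only increase under functors, which gives monotonicity. It behaves like a valuation under products, which gives additivity.

To see that the divisibility is finite we use the Frobenius of topological Hochschild homology, in the spirit of the work of Kaledin \cite{kaledin} and Mathew \cite{mathew} on the degeneration theorem. The version with coefficients comes from \cite{LM, KMN}; Matsumoto \cite{matsumoto} has applied it to derived invariance of quasi-$F$-split heights. Measuring a class by the position of its Frobenius image is also the idea behind root invariants \cite{MR} and $F$-thresholds \cite{MTW}.

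Three things are not proved here. First, the limit is taken along an ultrafilter, and we do not know whether $\delta$ depends on it in the cases where the two theorems leave its value undetermined. Second, we say nothing about semicontinuity in families, which is another test in \cite{EL}. Third, the inequality $\rdim \leq \delta$, which would imply Orlov's conjecture for smooth projective varieties, is obtained only when $\delta < 1$.

Section~\ref{sec: preliminaries} collects facts about Hochschild homology and Tate cohomology. Section~\ref{sec: slopes} attaches a slope to every Hochschild class. The two theorems are proved in Sections~\ref{sec: dimension} and~\ref{sec: small}. Appendix~\ref{sec: radical} supplies the Auslander--Reiten theory used in Section~\ref{sec: small}.

\section{Preliminaries}
\label{sec: preliminaries}

The field $k$ is algebraically closed of characteristic zero. Complexes are graded homologically, so $[1]$ raises degrees by one. The letters $\T$ and $\mA$ denote nonzero smooth proper idempotent-complete pretriangulated dg categories over $k$. A choice of a generator $G$ identifies $\T$ with $\Perf A$, where $A$ is the dg algebra of endomorphisms of $G$. Functors are given by perfect bimodules, and their morphisms are taken in the derived category of bimodules. The Serre functor $S$ corresponds to $A^*$. We call $\mA$ a \emph{retract} of $\T$ if $\Id_\mA$ is a direct summand of a composition $\mA \to \T \to \mA$. An admissible subcategory is a retract.

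The \emph{diagonal dimension} $\ddim \T$ is the least $d$ such that, for some generator, the bimodule $A$ is a direct summand of an iterated extension of $d+1$ finite sums of shifts of $A \otimes A$. It is finite and subadditive under tensor products \cite{EL}. If $[a_n, b_n]$ is the smallest interval containing the degrees of the homology of the $n$-th derived tensor power of $A^*$ over $A$, then $\lS \T = \lim a_n/n$ and $\uS \T = \lim b_n/n$. Finally, $\rdim \T = 0$ means that $\T$ has finitely many indecomposable objects up to isomorphism and shift.

For an endofunctor $M$ of $\T$ we write $\HH(\T, M) = \HH(A, M)$ for the Hochschild complex of $A$ with coefficients in the bimodule $\Hom(G, MG)$, which we also call $M$. A cycle $m \in M$ of degree zero has a class $[m] \in \HH_0(\T, M)$. We use the following standard facts (see, e.g., \cite{polishchuk}).
\begin{enumerate}
\item[(H1)] A functor $F\colon \T \to \T'$ with a morphism $\psi\colon FM \to M'F$ induces a map $(F, \psi)_*\colon \HH_0(\T, M) \to \HH_0(\T', M')$. These maps are compatible with composition, additive under direct sums, and linear in $\psi$.
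\item[(H2)] There is a K\"unneth isomorphism $\HH(\T, M) \otimes \HH(\T', M') \simeq \HH(\T \otimes \T', M \otimes M')$. If $M$ is an equivalence, the functor $\Hom\colon \T^\op \otimes \T \to \Perf k$ intertwines $M^\op \otimes M$ with the identity, and the induced pairing $\HH_0(\T^\op, M^\op) \otimes \HH_0(\T, M) \to k$ is perfect. Indeed, $(\T^\op, M^\op)$ is dual to $(\T, M)$ among categories with an autoequivalence, and $\HH$ is a monoidal functor.
\item[(H3)] There is an isomorphism $\HH_0(\T, M)^* \cong \Hom(M, S)$, natural in $M$.
\end{enumerate}

A \emph{pair} over a commutative ring $R$ is a dg $R$-algebra $A$ with a bimodule $M$, both homotopically flat over $R$. For an odd prime $p$ its \emph{cyclic power} $C^{(p)}(A, M)$ is the total complex of the simplicial complex
\[
  [q] \mapsto (M \otimes A^{\otimes q})^{\otimes p}.
\]
The factors are arranged in a circle, and each face map multiplies neighbours at $p$ equally spaced places. The cyclic group $C_p$ acts by rotation. The underlying complex computes $\HH(A, M^p)$, where $M^p$ is the derived tensor power over $A$. By the Eilenberg--Zilber theorem the shuffle map is an equivariant quasi-isomorphism
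\begin{equation}
  \label{eq: shuffle}
  C^{(p)}(A, M) \otimes C^{(p)}(A', M') \to C^{(p)}(A \otimes A', M \otimes M').
\end{equation}
A morphism of pairs $(A, M) \to (A', M')$ is allowed to send $1$ to an idempotent $e$ and $M$ to $eM'e$. Such a morphism acts through the zigzag of unital morphisms $(A, M) \leftarrow (A \times R, M) \to (A', M')$, whose left arrow induces quasi-isomorphisms on $\HH$ and on all $C^{(p)}$. If the morphism is a Morita equivalence which matches the bimodules, then so does the right arrow.

The same simplicial formula defines a spectrum $\THH^{(p)}(A, M)$ with a $C_p$-action for a ring spectrum $A$ and a bimodule $M$. The Tate diagonals \cite[Sec.~III.1--III.3]{NS} of the spectra $M \otimes A^{\otimes q}$ assemble into the following map. It is our only input from homotopy theory.

\begin{theorem}[{\cite[Construction~6.31]{KMN}, cf.~\cite{LM}}]
  \label{thm: frobenius}
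  There is a map of spectra $\THH(A, M) \to \THH^{(p)}(A, M)^{tC_p}$, natural in $(A, M)$. When $A$ and $M$ are the sphere spectrum, it is the unit map.
\end{theorem}

Now let $V$ be a discrete valuation ring with uniformizer $p$, and let $C$ be a complex of $V[C_p]$-modules with homology bounded below. Its Tate cohomology fits into exact sequences
\[
  H^{-i}(C_p, C) \to \tH^{-i}(C_p, C) \xrightarrow{\partial} H_{i-1}(C_p, C).
\]
We call a Tate class \emph{integral} if it lies in the kernel of $\partial$. A generator $t \in H^2(C_p, \Z)$ acts invertibly on Tate cohomology and preserves integral classes. Also $\tH^*(C_p, V) = (V/p)[t^{\pm 1}]$. For $\xi \in \tH^0(C_p, C)$ put
\[
  \nu(\xi) = \sup \{\, 2j \mid t^{-j}\xi \text{ is integral} \,\}.
\]

\begin{lemma}
  \label{lem: valuation}
  The number $\nu$ has the following properties.
  \begin{enumerate}
  \item[(a)] It does not decrease under morphisms in the derived category of $V[C_p]$.
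  \item[(b)] If $H_i(C) = 0$ for $i < a$, then $\nu(\xi) \geq a - 1$. If $H_i(C) = 0$ for $i > b$ and $\xi \neq 0$, then $\nu(\xi) \leq b$.
  \item[(c)] $\nu(\xi) + \nu(\xi') \leq \nu(\xi \otimes \xi') \leq \nu(\xi) + \nu(\xi') + 4$, where $\xi \otimes \xi' \in \tH^0(C_p, C \otimes^L_V C')$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (a) is clear. Part (b) holds because $H_{2j-1}(C_p, C) = 0$ for $2j \leq a$ and $H^{-2j}(C_p, C) = 0$ for $2j > b$. A product of integral classes is integral, which gives the first inequality in (c).

  For the second, suppose that $\nu(\xi) = 2n$ and $\nu(\xi') = 2n'$ are finite, and let $K$ be the fraction field of $V$. The class $\partial(t^{-n-1}\xi) \in H_{2n+1}(C_p, C)$ is nonzero, so it is detected by a homomorphism to the injective cogenerator $K/V$. This homomorphism is induced by an equivariant morphism $C \to (K/V)[2n+1]$, which therefore does not kill $\xi$. The connecting map $K/V \to V[1]$ is an isomorphism on Tate cohomology. We obtain $\eta\colon C \to V[2n+2]$ with $\eta(\xi) \neq 0$, and similarly $\eta'$. Since $\tH^*(C_p, V)$ is a domain, $\eta \otimes \eta'$ does not kill $\xi \otimes \xi'$. Now apply (a) and (b) to its target $V[2n + 2n' + 4]$.
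\end{proof}

\section{Slopes of Hochschild classes}
\label{sec: slopes}

We first work over a number field $K$. Let $O$ be its ring of integers with one nonzero integer inverted. Let $(A, M)$ be a pair over $O$ and let $x \in \HH_0(A_K, M_K)$. Since $K$ is \'etale over $\Q$, this group is the same whether it is computed over $K$ or over $\Q$. Hence it equals $\pi_0\THH(A, M) \otimes \Q$, and $x$ lifts to $\pi_0\THH(A, M)[1/N]$ for some $N$. For $p \nmid N$ we define $\varphi_p(x)$ as the image of the lift under
\[
  \pi_0\THH(A, M)[1/N] \to \pi_0\bigl(\THH^{(p)}(A, M)^{tC_p}\bigr)[1/N] \to \tH^0(C_p, C^{(p)}(A, M)).
\]
Here the first map comes from Theorem~\ref{thm: frobenius}. The second replaces tensor products over the sphere by those over $O$; its target is killed by $p$.

Two lifts differ by a torsion element, so they give the same $\varphi_p(x)$ for $p \gg 0$. For the same reason, a morphism of pairs $f$ satisfies
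\begin{equation}
  \label{eq: natural}
  \varphi_p(f_*x) = f_*\varphi_p(x) \quad \text{for } p \gg 0.
\end{equation}
For the pair $(O, O)$ we have $\varphi_p(1) = 1$. A cycle $m \in M$ of degree zero is a morphism $(O, O) \to (A, M)$, so
\begin{equation}
  \label{eq: power}
  \varphi_p([m]) \text{ is the class of the invariant cycle } m^{\otimes p} \quad \text{for } p \gg 0.
\end{equation}

Fix for every prime $p$ a place of $\overline{\Q}$ above it, and regard $K$ as a subfield of $\overline{\Q}$. For $p \gg 0$ the local ring $V$ of $O$ at this place has uniformizer $p$. We write $\nu_p(x)$ for the value of $\nu$ on the image of $\varphi_p(x)$ over $V$.

\begin{lemma}
  \label{lem: short cycles}
  Suppose that $A$ is smooth and proper over $O$, that $M$ is perfect, and that $x$ is represented by a Hochschild cycle in $\bigoplus_{q \leq d} M_K \otimes A_K^{\otimes q}[q]$. Then $\nu_p(x) \geq -(d+2)p - 1$ for $p \gg 0$.
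\end{lemma}
\begin{proof}
  Put $c = d+2$. We will lift $x$ to a pair whose algebra lives in degrees $\geq 0$ and whose bimodule lives in degrees $\geq -c$. We may assume that $A$ and $M$ are torsion-free. Define a dg category $\mathcal{G}$ with set of objects $\Z$ and a bimodule $\mathcal{N}$ over it by canonical truncation:
  \[
    \mathcal{G}(i, j) = \tau_{\geq j-i}A \subset A, \qquad \mathcal{N}(i, j) = \tau_{\geq j-i-c}M \subset M.
  \]
  The inclusions give a morphism $(\mathcal{G}, \mathcal{N}) \to (A, M)$. We claim that over $K$ the class $x$ comes from $\HH_0(\mathcal{G}, \mathcal{N})$.

  Extend scalars to $K$. The units $1 \in \mathcal{G}(i, j)$ for $j \leq i$ span a subcategory $\mathcal{Z}$, the path category of the quiver with arrows $i \to i-1$. Using the bar resolution of $\mathcal{G}$ relative to $\mathcal{Z}$, we realize $\HH(\mathcal{G}, \mathcal{N}) \to \HH(A, M)$ as a simplicial map with components
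  \[
    f_q\colon \HH(\mathcal{Z}, \mathcal{N} \otimes^L_{\mathcal{Z}} \mathcal{G} \otimes^L_{\mathcal{Z}} \dots \otimes^L_{\mathcal{Z}} \mathcal{G}) \to M \otimes A^{\otimes q}.
  \]
  Let $P_u$ be the $\mathcal{Z}$-bimodule with $P_u(i, j) = K$ for $j - i \leq u$ and $P_u(i,j) = 0$ otherwise. It is the graph of a translation, so $P_u \otimes^L_{\mathcal{Z}} P_{u'} = P_{u+u'}$. As a $\mathcal{Z}$-bimodule, $\mathcal{G}$ is quasi-isomorphic to $\bigoplus_r H_r(A) \otimes P_r[r]$, and $\mathcal{N}$ to $\bigoplus_r H_r(M) \otimes P_{r+c}[r]$. Thus $f_q$ is a direct sum of augmentation maps $\HH(\mathcal{Z}, P_{r+c})[r] \to K[r]$.

  The complex $\HH(\mathcal{Z}, P_u)$ is the cone of $\bigoplus_i P_u(i-1, i) \to \bigoplus_i P_u(i, i)$. For $u \geq 1$ it is the chain complex of a line, and the augmentation is a quasi-isomorphism. For $u \leq 0$ it is concentrated in degree zero. So the cone of $f_q$ has homology only in degrees $\leq 1 - c$. The cone of the map of $d$-skeleta then has homology only in degrees $\leq d + 1 - c = -1$, and the claim follows.

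  The lift of $x$ involves only finitely many objects, say those with $|i| \leq l$. Return to $O$, and let $(B, N)$ be the pair obtained by evaluating $\mathcal{G}$ and $\mathcal{N}$ on the formal sum of shifted objects $\bigoplus_{|i| \leq l} i[-i]$. Then $B$ lives in degrees $\geq 0$ and $N$ in degrees $\geq -c$, so $C^{(p)}(B, N)$ lives in degrees $\geq -cp$. This pair maps to a pair of graded matrices over $(A, M)$, which is Morita equivalent to $(A, M)$. We conclude by \eqref{eq: natural} and Lemma~\ref{lem: valuation}(a), (b).
\end{proof}

To pass from number fields to $k$, consider the set of triples $s = (R, y, p)$, where $R \subset k$ is a finitely generated subring, $y\colon R \to \overline{\Q}$ is a homomorphism, and $p$ is a prime. Say that a property holds for \emph{almost all} $s$ if there is an $R_0$ such that, for every $R \supset R_0$ and every $y$, it holds for all sufficiently large $p$. The bound on $p$ may depend on $R$ and $y$. Every $R$ has a $\overline{\Q}$-point, so this defines a proper filter. We fix once and for all an ultrafilter $\mathcal{U}$ containing it.

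A smooth proper dg algebra over $k$ has a smooth proper model over some $R_0$ \cite{toen}, and it is homotopically finitely presented \cite{TV}. Consequently, any finite collection of such algebras, perfect bimodules, morphisms, equivalences and Hochschild classes is defined over some $R_0$, and two models become equivalent over a larger ring. For $R \supset R_0$ the map $y$ lands in a ring $O$ as above, with $K$ the fraction field of $y(R)$. So a class $x \in \HH_0(A, M)$ specializes to a class $x_y$, and $\nu_p(x_y)$ is independent of all choices for almost all $s$.

\begin{definition}
  The \emph{slope} of $x \in \HH_0(\T, M)$ is $v(x) = \lim_{\mathcal{U}} \nu_p(x_y)/p \in [-\infty, \infty]$.
\end{definition}

\begin{proposition}
  \label{prop: slopes}
  The slope does not depend on the generator of $\T$. Moreover:
  \begin{enumerate}
  \item[(a)] $v((F, \psi)_*x) \geq v(x)$ for all $(F, \psi)$ as in \textup{(H1)};
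  \item[(b)] $v(x) \geq -\ddim \T - 2$;
  \item[(c)] $v([m] \otimes x') = v([m]) + v(x')$ for a cycle $m \in M$ and any $x' \in \HH_0(\T', M')$;
  \item[(d)] the class $1 \in \HH_0(\Perf k, \Id)$ has slope zero;
  \item[(e)] if $x \in \HH_0(\T, S)$ has finite slope, then $\lS \T \leq v(x) \leq \uS \T$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Given two generators $G$ and $G'$, the pairs attached to them map to the pair attached to $G \oplus G'$ by Morita equivalences. These induce quasi-isomorphisms of cyclic powers, so by \eqref{eq: natural} the three slopes agree.

  (a) Choose a generator of $\T'$ which has $FG$ as a direct summand. Then $(F, \psi)_*$ is induced by a morphism of pairs, and we use \eqref{eq: natural} and Lemma~\ref{lem: valuation}(a).

  (b) Choose a generator which realizes $d = \ddim \T$. Let $\mathrm{Bar}$ be the bar resolution of the bimodule $A$. Each projection $\mathrm{Bar}/\mathrm{Bar}_{<q} \to \mathrm{Bar}/\mathrm{Bar}_{\leq q}$ is zero on homology. A composition of $d+1$ such maps kills every morphism from an iterated extension of $d+1$ free bimodules. Hence $A \to \mathrm{Bar}/\mathrm{Bar}_{\leq d}$ is zero in the derived category. Every class $x$ therefore has a representative as in Lemma~\ref{lem: short cycles}.

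  (c) Consider the morphism $(A', M') \to (A \otimes A', M \otimes M')$ given by $a' \mapsto 1 \otimes a'$ and $m' \mapsto m \otimes m'$. It takes $x'$ to $[m] \otimes x'$. On cyclic powers it is the shuffle product \eqref{eq: shuffle} with $m^{\otimes p}$. By \eqref{eq: natural} and \eqref{eq: power}, after specialization we have $\varphi_p([m] \otimes x') = \varphi_p([m]) \otimes \varphi_p(x')$ for almost all $s$. Now apply Lemma~\ref{lem: valuation}(c).

  (d) We have $\varphi_p(1) = 1 \in \tH^0(C_p, V)$ and $\nu(1) = 0$.

  (e) Over $R_0$, write the diagonal bimodule as a summand of a finite extension of bimodules $(A \otimes A)[i]$ with $|i| \leq c$. If bimodules $X$ and $X'$ have Tor-amplitude in $[a, b]$ and $[a', b']$ over the base ring, it follows that $X \otimes^L_A X'$ has Tor-amplitude in $[a + a' - c, b + b' + c]$, and $\HH(A, X)$ has Tor-amplitude in $[a - c, b + c]$.

  Fix $n$. After enlarging $R_0$, the bimodule $(A^*)^n$ has Tor-amplitude in $[a_n, b_n]$. Cutting $p$ factors into groups of $n$, we see that for almost all $s$ the homology of $C^{(p)}(A, A^*)$ lies in degrees between $(a_n - c)p/n - c'$ and $(b_n + c)p/n + c'$, with $c'$ independent of $s$. Since $v(x)$ is finite, $\varphi_p(x_y)$ is nonzero over $V$ for $s$ in a set belonging to $\mathcal{U}$. Lemma~\ref{lem: valuation}(b) gives $(a_n - c)/n \leq v(x) \leq (b_n + c)/n$. Let $n \to \infty$.
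\end{proof}

\section{The dimension of a category}
\label{sec: dimension}

\begin{definition}
  We let $\delta(\T)$ be the supremum of the slopes of nonzero classes in $\HH_0(\T, M)$, taken over all endofunctors $M$ of $\T$.
\end{definition}

This description is suited to proving monotonicity. For additivity we need to know where the supremum is attained. Let $Z = \HH^0(\T)$, a finite-dimensional commutative algebra. By (H3) we have $\HH_0(\T, S) = Z^*$ as $Z$-modules. In particular, every algebra homomorphism $\chi\colon Z \to k$ is a class in $\HH_0(\T, S)$. We call these the \emph{fundamental classes} of $\T$. There is one for each connected factor.

\begin{lemma}
  \label{lem: fundamental}
  The number $\delta(\T)$ is the largest slope of a fundamental class. Every fundamental class has the form $[m]$ for a cycle $m \in A^*$.
\end{lemma}
\begin{proof}
  Let $0 \neq x \in \HH_0(\T, M)$. By (H3) some morphism $M \to S$ takes $x$ to a nonzero element of $Z^*$. Composing with an element of $Z = \End(S)$, we may arrange that the image is any given element of a simple submodule of the module it generates. The simple submodules of $Z^*$ are the lines spanned by the fundamental classes. Thus $v(x) \leq v(\chi)$ for some $\chi$, by Proposition~\ref{prop: slopes}(a).

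  The map $H_0(A^*) \to \HH_0(\T, S)$ is dual to the homomorphism $Z \to H_0(A)$. A nonzero idempotent of $Z$ cuts out a nonzero summand of the bimodule $A$, so it is not in the kernel. The kernel is therefore nilpotent, and every $\chi$ vanishes on it.
\end{proof}

By \eqref{eq: power} this is the description of $\delta$ given in the introduction.

\begin{theorem}
  \label{thm: main}
  The function $\delta$ takes values in $[0, \infty)$, and
  \begin{enumerate}
  \item $\delta(\Db(X)) = \dim X$ for every smooth projective variety $X$;
  \item $\delta(\mA) \leq \delta(\T)$ if $\mA$ is an admissible subcategory, or more generally a retract, of $\T$;
  \item $\delta(\T \otimes \T') = \delta(\T) + \delta(\T')$;
  \item $\lS \T \leq \delta(\T) \leq \min(\uS \T, \ddim \T)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We begin with (2). Take functors $\Phi\colon \mA \to \T$ and $\Psi\colon \T \to \mA$, and morphisms $i\colon \Id \to \Psi\Phi$ and $r\colon \Psi\Phi \to \Id$ with $ri = 1$. For an endofunctor $M$ of $\mA$ put $M' = \Phi M \Psi$. The morphisms $\Phi M i\colon \Phi M \to M'\Phi$ and $rM\Psi\colon \Psi M' \to M\Psi$ give maps
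  \[
    \HH_0(\mA, M) \to \HH_0(\T, M') \to \HH_0(\mA, M).
  \]
  Their composition is induced by the functor $\Psi\Phi = \Id \oplus F$ with the morphism $Mi \circ rM$. This morphism is the direct sum of the identity of $M$ and the zero map $FM \to MF$. By (H1) the composition is the identity. So the first map is injective, and it does not decrease slopes. This proves (2).

  The category $\Perf k$ is a retract of $\T$ by means of $G \otimes -$ and $\Hom(G, -)$. Hence $\delta(\T) \geq 0$ by Proposition~\ref{prop: slopes}(d).

  For (3), note that $\HH^*(\T \otimes \T') = \HH^*(\T) \otimes \HH^*(\T')$. These algebras are finite-dimensional, so their homogeneous elements of nonzero degree are nilpotent. It follows that the fundamental classes of $\T \otimes \T'$ are exactly the products $\chi \otimes \chi'$. Now use Lemma~\ref{lem: fundamental} and Proposition~\ref{prop: slopes}(c).

  For (4), let $\chi = [m]$ be a fundamental class of slope $\delta(\T)$. By (H2) there is a class $x' \in \HH_0(\T^\op, S^\op)$ such that the functor $\Hom$ takes $x' \otimes \chi$ to $1$. Parts (a)--(d) of Proposition~\ref{prop: slopes} give
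  \[
    0 = v(1) \geq v(x') + v(\chi) \geq -\ddim \T - 2 + \delta(\T).
  \]
  In particular $\delta(\T)$ is finite, and part (e) places it between the Serre dimensions. The same inequality for $\T^{\otimes n}$, combined with (3), reads $n\,\delta(\T) \leq n \ddim \T + 2$. Hence $\delta(\T) \leq \ddim \T$.

  Finally, the Serre functor of $\Db(X)$ is $- \otimes \omega_X[\dim X]$. Both Serre dimensions equal $\dim X$, so (1) follows from (4).
\end{proof}

\begin{corollary}
  \label{cor: serre}
  We have $\uS \T \geq 0$. For an admissible subcategory $\mA \subset \T$ we have $\lS \mA \leq \min(\uS \T, \ddim \T)$. If $\mA \subset \Db(X)$ satisfies $S_\mA^b \simeq [a]$ with $b > 0$, then $0 \leq a/b \leq \dim X$.
\end{corollary}
\begin{proof}
  Combine parts (2) and (4) of Theorem~\ref{thm: main}. In the last case both Serre dimensions of $\mA$ equal $a/b$.
\end{proof}

\section{Categories of dimension less than one}
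\label{sec: small}

To bound $\delta$ from below we have to divide $m^{\otimes p}$ by a high power of $t$. This can be done when $m^2$ vanishes in the tensor algebra together with many of its Massey powers. Below $M$ is a cofibrant perfect bimodule, $N = M[-1]$, and products are taken in the tensor algebra $\bigoplus_j N^{\otimes_A j}$. We take $A$ and $M$ to be extended from cofibrant models over some $R_0$.

\begin{proposition}
  \label{prop: massey}
  Let $m \in M$ be a cycle of degree zero and let $n \geq 2$. Suppose that there are elements $b_j \in N^{\otimes_A j}$ of degree $-1$, for $1 \leq j \leq n$, with $b_1 = m$ and
  \begin{equation}
    \label{eq: MC}
    db_j + \sum_{i=1}^{j-1} b_i b_{j-i} = 0.
  \end{equation}
  Then $v([m]) \geq (n-1)/(n+1)$.
\end{proposition}
\begin{proof}
  The elements $b_1, \ldots, b_n$ are defined over a finitely generated ring, so we may specialize them and work over $V$, with $p > n+1$. Let $Q$ be the tensor product over $A$ of $p$ copies of $N$ arranged in a circle. The bimodule $M$ is cofibrant and a cyclic permutation of $p$ letters is even. Hence the augmentation $C^{(p)}(A, M) \to Q[p]$ is an equivariant quasi-isomorphism.

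  Call a subset of $\Z/p$, or of an interval of integers, \emph{sparse} if it does not contain $n$ consecutive elements. Let $J \subset \Z/p$ be sparse, with complement $\{i_1, \ldots, i_r\}$ listed in cyclic order. The arcs $[i_a, i_{a+1})$ partition $\Z/p$, and their lengths $l_a$ are at most $n$. Placing $b_{l_a}$ on the $a$-th arc gives an element $b_{l_1} \cdots b_{l_r} \in Q$. Let $E$ be the span of the corresponding monomials $e_{i_1} \wedge \dots \wedge e_{i_r}$ in the exterior algebra on generators $e_i$ of degree $-1$, $i \in \Z/p$. It is closed under the differential $(\sum_i e_i) \wedge -$. The map
  \[
    E \to Q, \qquad e_{i_1} \wedge \dots \wedge e_{i_r} \mapsto b_{l_1} \cdots b_{l_r},
  \]
  is well defined and equivariant because the $b_j$ are odd. It is a chain map because, by \eqref{eq: MC}, both differentials cut one arc in two in all possible ways, with the sign $(-1)^a$ for the $a$-th arc. The invariant cycle indexed by $J = \varnothing$ goes to $\pm m^{\otimes p}$. By \eqref{eq: power} and Lemma~\ref{lem: valuation}(a), (b) it suffices to show that
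  \begin{equation}
    \label{eq: connectivity}
    H_i(E[p]) = 0 \quad \text{for } i < (n-1)\bigl(\lfloor p/(n+1) \rfloor - 1\bigr).
  \end{equation}

  This is a standard computation (cf.~\cite{kozlov}). The complex $E[p]$ has a basis of sparse sets $J$, in degree $|J|$, and its differential is the signed sum of all ways to delete one element. Let $L_r$ be the analogous complex for the interval $\{1, \ldots, r\}$, and suppose that $r \geq n+1$. The sets $J$ for which $J \cup \{1\}$ is sparse span an acyclic subcomplex. The remaining sets contain $2, \ldots, n$ and omit $1$ and $n+1$. So $L_r \simeq L_{r-n-1}[n-1]$. By induction, for every $r$ the homology of $L_r$ vanishes in degrees below $(n-1)\lfloor r/(n+1) \rfloor$.

  Filter $E[p]$ by the length $l \leq n-1$ of the maximal run of consecutive elements of $J$ containing $0$. The quotient for $l = 0$ is $L_{p-1}$. For $l \geq 1$ it is a sum of copies of $L_{p-l-2}[l]$. This proves \eqref{eq: connectivity}.
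\end{proof}

We construct the elements $b_j$ with the help of Appendix~\ref{sec: radical}. It defines \emph{finite} objects, and the ideal $\J$ of morphisms killed by some power of the radical. The point is that in the absence of finite objects the functors $\J(U, -)$ are right exact on triangles whose connecting morphism lies in $\J$.

\begin{proposition}
  \label{prop: at least one}
  If $\T$ has no nonzero finite objects, then $\delta(\T) \geq 1$.
\end{proposition}
\begin{proof}
  Let $M$ be a cofibrant model of $A^*$. Choose a cycle $m \in M$ whose class is a functional on $H_0(A)$ which vanishes on the radical and is nonzero on $1$. Then $[m] \neq 0$, and $m\colon A \to SA$ lies in $\J$. By Proposition~\ref{prop: massey} it is enough to solve \eqref{eq: MC} for all $j$, starting from $b_1 = m$.

  Suppose that $b_1, \ldots, b_j$ have been found. For $0 \leq i \leq j+1$ consider the perfect right module
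  \[
    Y_i = A \oplus N \oplus \dots \oplus N^{\otimes_A (i-1)}, \qquad Dz = dz + (b_1 + \dots + b_j)z,
  \]
  where tensors of length $\geq i$ are set to zero, so that $Y_0 = 0$. The equations \eqref{eq: MC} give $D^2 = 0$. For $i \leq j$ the tensors of positive length in $Y_{i+1}$ form the submodule $Y_i \otimes_A N = SY_i[-1]$. We get triangles
  \[
    SY_i[-1] \to Y_{i+1} \to A \xrightarrow{w_i} SY_i,
  \]
  where $w_i$ is represented, up to sign, by $b_1 + \dots + b_i$. Let $\pi_i\colon Y_{i+1} \to Y_i$ be the projection. For $i \geq 1$ the triple $(S\pi_{i-1}[-1], \pi_i, 1_A)$ is a morphism from the $i$-th triangle to the previous one.

  As part of the induction we assume that $w_i \in \J$ for all $i \leq j$. Then $\pi_j$ is surjective on $\J(U, -)$ for every $U$. Indeed, this is trivial for $\pi_0$. By Proposition~\ref{prop: right exact} the functor $\J(U, -)$ turns our triangles into right exact sequences. Since $\J$ is invariant under $S[-1]$, a diagram chase passes surjectivity from $\pi_{i-1}$ to $\pi_i$.

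  It follows that $w_j$ lifts along $S\pi_j$ to some $w_{j+1} \in \J(A, SY_{j+1})$. The map of complexes $Y_{j+1} \otimes_A N \to Y_j \otimes_A N$ is surjective with kernel $N^{\otimes_A (j+1)}$. So the lift can be represented by a cycle of the form $b_1 + \dots + b_j + b_{j+1}$. In length $j+1$ the cycle condition is the required equation for $b_{j+1}$.
\end{proof}

\begin{theorem}
  \label{thm: small}
  We have $\delta(\T) < 1$ if and only if $\rdim \T = 0$. In this case $\T$ is a finite product of derived categories of ADE quivers, and $\delta(\T) = 1 - 2/h$, where $h$ is the largest of their Coxeter numbers. In particular $\delta(\T) = 0$ only for finite products of copies of $\Perf k$.
\end{theorem}
\begin{proof}
  Write $\T = \T_0 \times \T_1$ as in Lemma~\ref{lem: finite objects}. If $\rdim \T > 0$, then $\T_1 \neq 0$, and $\delta(\T) \geq \delta(\T_1) \geq 1$ by Proposition~\ref{prop: at least one}.

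  Suppose that $\rdim \T = 0$. Hanihara \cite{hanihara} proved that an $\mathrm{Ext}$-finite idempotent-complete algebraic triangulated category over $k$ with finitely many indecomposables up to shift is the derived category of a finite disjoint union of ADE quivers. On a factor with Coxeter number $h$ we have $S^h \simeq [h-2]$ \cite{MY}, so this factor has dimension $1 - 2/h$. The largest of these numbers is at most $\delta(\T)$ by monotonicity. It also equals $\uS \T$, which is at least $\delta(\T)$.
\end{proof}

\begin{corollary}
  \label{cor: products}
  Let $X$ and $Y$ be smooth projective varieties.
  \begin{enumerate}
  \item Suppose that $\T_1 \otimes \dots \otimes \T_r$ is an admissible subcategory of $\Db(X)$. If no $\T_i$ is a product of copies of $\Perf k$, then $r \leq 3\dim X$. If $\rdim \T_i > 0$ for all $i$, then $r \leq \dim X$.
  \item If $\T \otimes \Db(Y)$ is an admissible subcategory of $\T \otimes \Db(X)$ for some $\T$, then $\dim Y \leq \dim X$.
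  \end{enumerate}
\end{corollary}
\begin{proof}
  Apply Theorem~\ref{thm: main}. In the two cases of (1), Theorem~\ref{thm: small} gives $\delta(\T_i) \geq 1/3$ and $\delta(\T_i) \geq 1$ respectively.
\end{proof}

\begin{remark}
  The number $\delta$ can be arbitrarily far from both Serre dimensions. The Kronecker quiver with two arrows whose degrees differ by $w > 0$ has Serre dimensions $1 - w$ and $1 + w$ \cite{EL}. It is not of ADE type, and its diagonal has a two-term projective resolution. Hence $\delta = 1$, as for the projective line.
\end{remark}

\appendix
\section{Morphisms killed by a power of the radical}
\label{sec: radical}

The arguments below belong to Auslander--Reiten theory and are close in spirit to \cite{IT}. We work in the homotopy category of $\T$, which is Krull--Schmidt with finite-dimensional morphism spaces. Let $\rad$ be its radical and put $\rad^\infty = \bigcap_n \rad^n$. By Serre duality the following conditions on $f\colon X \to Y$ are equivalent: $\rad^n \circ f = 0$; $f \circ \rad^n = 0$; $f$ is orthogonal to $\rad^n(Y, SX)$. Let $\J$ be the ideal of morphisms which satisfy them for some $n$. It is invariant under autoequivalences, and
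\begin{equation}
  \label{eq: dual}
  \J(X, Y)^* = \Hom(Y, SX)/\rad^\infty(Y, SX).
\end{equation}
We call an object $Z$ \emph{finite} if $\rad^n(Z, -) = 0$ for some $n$.

\begin{lemma}
  \label{lem: finite objects}
  If $Z$ is not finite, then $\rad^n(Z, -) \neq \rad^{n+1}(Z, -)$ for all $n$. There is a decomposition $\T = \T_0 \times \T_1$, with either factor possibly zero, in which $\T_0$ has finitely many indecomposables up to shift and $\T_1$ has no nonzero finite objects.
\end{lemma}
\begin{proof}
  Every indecomposable object starts an Auslander--Reiten triangle \cite{RVdB}. Taking direct sums, for every $Z$ we get a triangle $Z \to Z_1 \to S^{-1}Z[1]$ whose first map is radical, and every radical morphism out of $Z$ factors through that map. Iterating, we get $u_n\colon Z \to Z_n$ with $\rad^n(Z, -) = \Hom(Z_n, -) \circ u_n$ and $\rad^{n+1}(Z, -) = \rad(Z_n, -) \circ u_n$. If these two functors agree, then $u_n = ru_n$ for a radical, hence nilpotent, endomorphism $r$ of $Z_n$. So $u_n = 0$ and $Z$ is finite.

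  Finite objects are closed under shifts, summands and $S^{\pm 1}$. They are also closed under extensions. Indeed, if $\rad^n$ vanishes on the outer terms of a triangle $X \to Y \to Z$, then every element of $\rad^n(Y, -)$ factors through $Z$, so $\rad^{2n}(Y, -) = 0$. Let $\T_0$ be the subcategory of finite objects. If $Z \in \T_0$, then all $Z_n$ lie in $\T_0$.

  Let $f\colon Z \to X$ be nonzero, with $Z$ finite and $X$ indecomposable. Then $f \in \rad^n \setminus \rad^{n+1}$ for one of finitely many values of $n$. So $f = gu_n$ with $g$ not radical, and $X$ is a summand of $Z_n$. Thus there are finitely many such $X$, and all of them are finite. By Serre duality there are no nonzero morphisms in either direction between $\T_0$ and the remaining indecomposables. This gives the decomposition. Taking for $Z$ a generator of $\T_0$, we see that $\T_0$ has finitely many indecomposables up to shift.
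\end{proof}

\begin{proposition}
  \label{prop: right exact}
  Suppose that $\T$ has no nonzero finite objects. Let $X \xrightarrow{f} Y \xrightarrow{h} Z \xrightarrow{w} X[1]$ be a triangle with $w \in \J$. Then for every object $U$ the sequence
  \[
    \J(U, X) \to \J(U, Y) \to \J(U, Z) \to 0
  \]
  is exact.
\end{proposition}
\begin{proof}
  Choose $n$ such that $\rad^n$ kills $w$ on both sides. Then every element of $\rad^n(X, -)$ factors through $f$, and every element of $\rad^n(-, Z)$ factors through $h$.

  Let $g \in \J(U, Y)$ satisfy $hg = 0$, and write $g = fg'$. If $\rad^{n'} \circ g = 0$, then $\rad^{n'+n} \circ g' = 0$. This proves exactness in the middle, for every triangle with connecting morphism in $\J$. Put $H(-) = \Hom(-, SU)/\rad^\infty$. By \eqref{eq: dual} the sequence $H(Z) \to H(Y) \to H(X)$ is exact for every such triangle, and it remains to show that its first map is injective.

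  Suppose that $g\colon Z \to SU$ is not in $\rad^\infty$, while $gh$ is. Then $g \circ \rad^n \subset \rad^\infty$. Take the largest $l \geq 0$ with $g \circ \rad^l \not\subset \rad^\infty$. Composing $g$ with a suitable element of $\rad^l$, we obtain an indecomposable object $W$ and a morphism $g_0\colon W \to SU$ such that
  \[
    g_0 \notin \rad^\infty, \qquad g_0 \circ \rad \subset \rad^\infty.
  \]

  Fix any $j$. By Lemma~\ref{lem: finite objects} there is a morphism $u\colon W \to W'$ in $\rad^j \setminus \rad^{j+1}$. Choose a functional on $\Hom(W, W')$ which kills $\rad^{j+1}$ and does not kill $u$. By Serre duality it is a morphism $w'\colon W' \to SW$ in $\J$ with $w'u \neq 0$. Let $C$ and $C'$ be the fibres of $w'u$ and $w'$. The octahedral axiom gives a triangle
  \[
    C \to W \oplus C' \to W' \to C[1].
  \]
  Its second map restricts to $u$ on $W$. Its third map factors through $w'$, and so lies in $\J$. The component $C \to W$ is not a split epimorphism, since $w'u \neq 0$. As $W$ is indecomposable, this component is radical. Hence $(g_0, 0) \in H(W \oplus C')$ maps to zero in $H(C)$. By exactness in the middle, $g_0$ factors through $u$ modulo $\rad^\infty$, so $g_0 \in \rad^j$. Since $j$ was arbitrary, $g_0 \in \rad^\infty$, a contradiction.
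\end{proof}

\end{document}
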